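\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\m{\mathbf m}
\def\B{\mathcal B}
\def\U{\mathcal U}
\def\D{\mathcal D}
\def\G{\mathcal G}
\def\PH{\mathcal{PH}}
\def\E{\mathbb E}
\def\Pr{\mathbb P}
\def\R{\mathbb R}
\def\x{\mathbf x}
\def\y{\mathbf y}
\def\vv{\mathbf v}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\title[Hyperbolic physical measures]{Hyperbolicity of physical measures for partially hyperbolic systems with one-dimensional center}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study partially hyperbolic diffeomorphisms and local diffeomorphisms with one-dimensional center on closed manifolds of any dimension. For every $2\le r\le\infty$, we prove that a $C^r$-open and dense set of them have finitely many physical measures, that all these measures are hyperbolic and vary continuously with the mapping, and that their basins cover Lebesgue almost every point.
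\end{abstract}

\maketitle

\section{Introduction}

Palis \cite{Pa} conjectured that, for most smooth dynamical systems, finitely many invariant measures account for the statistics of Lebesgue almost every orbit. Tsujii \cite{T} proved this for generic partially hyperbolic surface endomorphisms. He did so without deciding whether the central Lyapunov exponent of these measures vanishes, and he left two problems \cite[\S2]{T}. One is to show that, on an open and dense set, the physical measures are hyperbolic and vary continuously. The other is to extend the theory to diffeomorphisms in higher dimensions. In this paper we solve both problems when the center is one-dimensional and there are no critical points.

Let $M$ be a closed connected manifold of dimension $d$, with normalized volume $\m$. A local diffeomorphism $f:M\to M$ is \emph{partially hyperbolic with one-dimensional center} if there are continuous invariant subbundles $E^s\subset E^{cs}\subsetneq TM$ with $\dim E^{cs}/E^s=1$, and a Riemannian metric, such that the maps $D^sf$, $D^cf$, $D^uf$ induced on $E^s$, $E^{cs}/E^s$, $TM/E^{cs}$ satisfy
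\[
\|D^sf\|<\min\{1,\|D^cf\|\},\qquad \max\{1,\|D^cf\|\}<\|(D^uf)^{-1}\|^{-1}
\]
at every point. We allow $E^s=0$. Let $\PH^r$ be the space of such mappings of class $C^r$. The diffeomorphisms with a partially hyperbolic splitting $E^s\oplus E^c\oplus E^u$, $\dim E^c=1$, form an open subset of it. On the two-torus it contains the endomorphisms of \cite{T} that have no critical points.

The \emph{basin} of an invariant probability measure $\mu$ consists of the points $x$ with $n^{-1}\sum_{j<n}\delta_{f^jx}\to\mu$. The measure is \emph{physical} if its basin has positive volume, and \emph{hyperbolic} if none of its Lyapunov exponents vanishes.

\begin{theorem}\label{intro}
Let $2\le r\le\infty$. Every mapping in an open and dense subset of $\PH^r$ has finitely many physical measures. They are ergodic and hyperbolic, they vary continuously with the mapping, and their basins cover almost all of $M$.
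\end{theorem}

The main difficulty is to remove a zero central exponent by a perturbation that is small in the $C^r$ topology. A perturbation at spatial scale $\eta$ can only have size $\eta^r$. Besides its intended effect, it displaces orbits along the center. The invariant measure is not known to respond to such displacements in a Lipschitz way, so this side effect may well exceed the intended one.

We get around this by averaging over a Gaussian perturbation of $f$. The guiding observation is that \emph{a segment of an orbit sees the perturbation at finitely many points only}. Once the segment is given, a perturbation may be replaced by any other that has the same values at these points, and this other one can be far smoother. We use the observation in two main ways.

First, it shows that adding a little noise at a few moments hardly changes the distribution of orbits. From this we derive a renewal equation, and then exponential convergence to equilibrium, for almost every perturbed mapping.

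Second, suppose that the central exponent of a physical measure vanishes persistently. We find in its support a periodic orbit with negative central exponent. We then build a perturbation at a very small scale which makes orbits stay longer near this periodic orbit, and so lowers the exponent. By the observation, the cost of its side effect is the norm of a function that interpolates it along an orbit. Each further passage near the periodic orbit makes the interpolation more expensive, but is improbable in the same proportion. Hence the side effect is negligible on average, and we reach a contradiction.

Several of our tools are borrowed. The use of parameters to gain regularity of measures comes from the transversality method, as in \cite{PS} and \cite{T}. Our admissible measures follow \cite{T} and Gou\"ezel--Liverani \cite{GL}. Operator renewal equations were brought into dynamics by Sarig \cite{Sa}. The integration by parts is that of Gaussian analysis \cite{Bo}. That averaging over parameters can restore linear response was observed by Wormell and Gottwald \cite{WG}.

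\section{Statement of the main results}

Put $\varphi_f=\log\|D^cf\|$. The central exponent of an ergodic measure $\mu$ is $\int\varphi_f\,d\mu$. An invariant probability measure is a \emph{Gibbs $u$-state} if its conditional measures on strong unstable manifolds are absolutely continuous. It is an \emph{SRB measure} if the same holds on Pesin unstable manifolds. For non-invertible mappings these notions refer to the natural extension. The precise form of Theorem \ref{intro} is the following.

\begin{theorem}\label{main}
For $2\le r\le\infty$ there is an open and dense subset $\mathcal R^r\subset\PH^r$ with the following properties.
\begin{itemize}
\item[(a)] For $f\in\mathcal R^r$, no ergodic Gibbs $u$-state has zero central exponent.
\item[(b)] Each $f\in\mathcal R^r$ has finitely many physical measures. They are ergodic hyperbolic SRB measures, and the union of their basins has full volume.
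\item[(c)] On $\mathcal R^r$ the number of physical measures is locally constant, and the measures depend continuously on $f$ in the weak$^*$ topology.
\end{itemize}
\end{theorem}

We comment on earlier work. Finiteness and stability of physical measures are well understood when the sign of the central exponents is \emph{assumed}; see \cite{BV,ABV,AV}. Hua, Yang and Yang \cite{HYY} proved that (a) implies (b), and we use their theorem. Zero exponents were removed by smooth perturbations near particular systems by Shub and Wilkinson \cite{SW} and Dolgopyat \cite{D}; see \cite{SVV} for extensions that assume regularity of the invariant bundles, and \cite{VY} for skew products. The general theorem of Baraviera and Bonatti \cite{BB} concerns volume-preserving diffeomorphisms in the $C^1$ topology. Bortolotti \cite{Bor} carried Tsujii's method over to a class of three-dimensional attractors with neutral center. Theorem \ref{main} assumes no invariant volume, no regularity of the bundles and no central foliation.

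We do not treat endomorphisms with critical points, which are allowed in \cite{T}. Nor do we claim that the complement of $\mathcal R^r$ is negligible in a measure-theoretical sense.

Section \ref{pre} contains preliminaries and reduces Theorem \ref{main} to three statements. Section \ref{hyp} passes from density to openness. Section \ref{est} gives two estimates on orbits that come close to one another. Section \ref{reg} proves exponential convergence, and Section \ref{neu} removes the zero exponents.

\section{Preliminaries}\label{pre}

\subsection{Notation}
Fix $f\in\PH^\infty$ and a small $C^2$ neighborhood $\U$ of it. Put $u=d-\dim E^{cs}$. After shrinking the metric along $E^{cs}$, we have a narrow cone field around a smooth $u$-dimensional bundle that is invariant under every $g\in\U$, and whose vectors are expanded at least by $\kappa^{-1}>1$. Let $L\ge\max\{2,\kappa^{-1}\}$ bound $\|Dg\|$ on $\U$. The letters $C$ and $c$ denote large and small positive constants, which may change from place to place.

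The bundles $E^s$, $E^{cs}$ and the function $\varphi=\varphi_g$ are H\"older continuous, uniformly in $g\in\U$. Fix a smooth flag close to $E^s\subset E^{cs}$. Let $\varphi^{[j]}$ be defined like $\varphi$, with the pull-back of this flag by $g^j$, and its image under $Dg$, in place of the invariant flag. Pulling back contracts flags uniformly, so $|\varphi^{[j]}-\varphi|\le Ce^{-cj}$.

Suppose that $g$ varies, that the orbit $x_0,\dots,x_j$ stays fixed, and that $Dg(x_i)$ has velocity $\dot A_i$. The first variation of a pulled-back plane depends only on the restriction of $\dot A_i$ to that plane. Therefore
\begin{equation}\label{varphi}
|\dot\varphi^{[j]}(x_0)|\le C\sum_{i<j}\bigl(e^{-ci}\|\dot A_i|_{E^{cs}}\|+e^{-cj}\|\dot A_i\|\bigr).
\end{equation}
By the same contraction, the derivatives of $\varphi^{[j]}(x_0)$ of any fixed order with respect to $Dg(x_i)$ are $O(e^{-ci})$.

\subsection{Admissible manifolds and measures}
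An \emph{admissible manifold} is a complete $C^2$ immersed $u$-dimensional manifold $W$, tangent to the cone field, whose second fundamental form is bounded by a fixed large constant. This class is preserved by all $g\in\U$ and contains their strong unstable manifolds. We write $\m_W$ for the induced volume. Fix $r_0$ so small that, on intrinsic balls of radius $10Lr_0$, the ambient distance is at least $(1+\kappa)/2$ times the intrinsic one.

Given $g_1,g_2,\dots\in\U$, write $x_n=g_n\circ\dots\circ g_1(x_0)$. Cover the $n$-th image of $W$ by the $r_0$-balls centered at a maximal $r_0$-separated set. Their preimages in $W$ are the \emph{$n$-pieces}. They cover $W$ with bounded multiplicity. The logarithm of the Jacobian of $x_0\mapsto x_n$ along $W$ is uniformly Lipschitz in $x_n$; this is the usual bounded distortion. We shall use the following rule, which is immediate by induction.

\smallskip\noindent\textbf{Product rule.} \emph{Let $n_1\le\dots\le n_{h+1}$ and $A_1,\dots,A_h\subset W$. Suppose that, for each $n_i$-piece $D$, the $n_{i+1}$-pieces meeting $A_i\cap D$ have total volume at most $\theta_i\m_W(D)$. Then $\bigcap A_i$ has relative volume at most $\prod\theta_i$ in each $n_1$-piece.}\smallskip

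An \emph{admissible measure} is a complex measure $\psi\m_W$, where $\psi$ is supported in an $r_0$-ball of an admissible $W$ and $\|\psi\|_{\rm Lip}\le1$. Let $\B$ be the Banach space of measures on $M$ whose unit ball is the weak$^*$-closed convex hull of the admissible measures. Bounded distortion and partitions of unity give
\[
\|(g_n\circ\dots\circ g_1)_*\nu\|_\B\le C\|\nu\|_\B,\quad
\|\psi\nu\|_\B\le C\|\psi\|_{\rm Lip}\|\nu\|_\B,\quad
\|\psi\m\|_\B\le C\|\psi\|_{C^1}.
\]
For the last inequality, foliate small open sets by translates of an unstable manifold.

Let $(e_j)$ be a real orthonormal basis of eigenfunctions of the Laplacian, with eigenvalues $\lambda_j$. We use the weak norm $\|\nu\|_w=\sum_j(1+\lambda_j)^{-b}|\langle\nu,e_j\rangle|$, where $b$ is so large that $\sum_j(1+\lambda_j)^{-b}\|e_j\|_{C^1}<\infty$. It is dominated by the dual Lipschitz norm. Conversely, $|\langle\nu,e\rangle|\le C\|e\|_{C^\alpha}\|\nu\|_w^{c}$ for measures of bounded total variation, with $c$ depending on $\alpha>0$.

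Fix a smooth finite partition of unity $\{\beta\}$ on $M$ with supports of diameter less than $r_0/100$, and an admissible manifold $W_z$ through each $z\in M$. For $g_1,\dots,g_n\in\U$, let $(z_j)$ be the orbit of $z$ and $J_z$ the Jacobian of the composition along $W_z$ at $z$. Define $\nu_{z,\beta}$ by
\begin{equation}\label{nuz}
\langle\nu_{z,\beta},e\rangle=J_z\int(\beta e)(x_n)\,\mathbf 1\bigl[d(x_j,z_j)\le r_0/10\text{ for }j\le n\bigr]\,d\m_{W_z}(x_0),
\end{equation}
the integral being taken over the $r_0$-ball about $z$.

\begin{lemma}\label{net}
There are sets $Z_n\subset M$ with $\#Z_n\le e^{Cn}$, independent of the $g_j$, with the following property. The $n$-th image of any admissible measure is within $Ce^{-cn}$, in the dual Lipschitz norm, of a sum $\sum a_{z,\beta}\nu_{z,\beta}$ with $z\in Z_n$ and $\sum|a_{z,\beta}|\le C$.
\end{lemma}

\begin{proof}
Let $Z_n$ be $e^{-C'n}$-dense, with $C'$ large. On the $n$-th image of $W$, the support of $\beta$ splits into small clusters at mutual distance at least $r_0$. For each cluster whose preimage meets $\supp\psi$, pick a point $z'$ in the preimage and a nearest point $z\in Z_n$. By the graph transform, the $n$-th images of $W$ near $z'_n$ and of $W_z$ near $z_n$ are exponentially $C^1$-close. Their Jacobians, normalized at these points, are then exponentially close as well. So the image of $\psi\m_W$ on the cluster, multiplied by $\beta$, equals $J_z^{-1}(\psi(z')\nu_{z,\beta}+O(e^{-cn}))$. The numbers $J_z^{-1}$ have bounded sum by bounded distortion.
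\end{proof}

\subsection{Gibbs $u$-states}
Let $\iota$ embed $M$ in a small Euclidean ball. For small $\varepsilon$, the mapping $\hat g(x,y)=(g(x),\iota(x)+\varepsilon y)$ embeds the product of $M$ and the unit ball into its interior. Its attractor is the natural extension of $g$ and has a partially hyperbolic splitting with one-dimensional center. Thus results on partially hyperbolic attractors apply to $g$. A hat denotes the lift of an invariant set or measure. Besides the closing lemma of Katok \cite{Ka}, we use the following facts.

\begin{itemize}
\item[(G1)] \cite[\S11.2]{BDV} The Gibbs $u$-states form a compact convex set, which depends upper semi-continuously on $g$ in the $C^2$ topology and contains the ergodic components of its elements. It contains all limit points of $n^{-1}\sum_{j<n}g^j_*\nu$, when $\nu$ is $\m$ or an absolutely continuous probability on an admissible manifold. The support of a Gibbs $u$-state is \emph{$u$-saturated}, that is, its lift is a union of strong unstable leaves. The conditional densities on local leaves are bounded above and below.
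\item[(G2)] (\cite[Corollary E]{HYY}; see \cite{CM} for attractors.) If no ergodic Gibbs $u$-state has zero central exponent, then finitely many ergodic hyperbolic SRB measures have basins covering almost every point.
\end{itemize}

Let $K$ be compact, invariant and $u$-saturated. An \emph{unstable probability in $K$} is the projection to $M$ of a probability measure with compactly supported Lipschitz density on a leaf in $\hat K$. It belongs to $\B$.

\subsection{Measures on the space of mappings}
Fix a finite $r\ge2$ and an integer $a>r+d+4$. Let $\Omega$ be the Sobolev space $H^a$ of sections of $f^*TM$, and put
\[
f_\omega(x)=\exp_{f(x)}\omega(x).
\]
Let $\Omega_0$ be a small ball about $0$ in $\Omega$, and $\Omega_1$ the open ball of half the radius. Let $F_0:\Omega\to[0,1]$ be a smooth function of the norm, supported in $\Omega_0$ and equal to $1$ on $\Omega_1$.

Let $\Pr$ be the centered Gaussian measure on $\Omega$ with Cameron--Martin space $H^{a+d}$. It has full support. Put $s=2(a+d)$. For a smooth section $Y$, the Cameron--Martin product $(Y,\omega)$ is defined for all $\omega\in\Omega$ by moving the derivatives onto $Y$, and
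\begin{equation}\label{pair}
|(Y,\omega)|\le C\|Y\|_{C^s}\qquad(\omega\in\Omega_0).
\end{equation}

For a tuple $\y=(y_i)$ of distinct points, the Gaussian vector $\omega(\y)$ is non-degenerate. Let $\Pr_{\y,\vv}$ be the conditional law of $\omega$ given $\omega(\y)=\vv$, multiplied by the density of $\omega(\y)$ at $\vv$. The Cameron--Martin formula \cite{Bo} gives
\begin{equation}\label{CM}
\int\Theta\,d\Pr_{\y,\vv+Y(\y)}=\int\Theta(\omega+Y)\,e^{-(Y,\omega)-(Y,Y)/2}\,d\Pr_{\y,\vv}(\omega).
\end{equation}

Now consider finitely many finite orbits, with distinct non-random initial points, whose steps have the form $y_i\mapsto x_i=\tau_i(f_\omega(y_i))$. Here the $\tau_i$ are non-random diffeomorphisms close to the identity. We call $\x=(x_i)$ the \emph{path} and $\y=(y_i)$ its \emph{sources}. Each source is an initial point or an earlier point of the path. Put
\[
v_i(\x)=\exp_{f(y_i)}^{-1}\tau_i^{-1}(x_i),\qquad j(\x)=\prod_i|\det\partial v_i/\partial x_i|.
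\]

\begin{lemma}\label{gauss}
For bounded measurable $\Theta$ vanishing when $\omega\notin\Omega_0$,
\begin{equation}\label{dens}
\E\,\Theta(\omega,\x(\omega))=\int j(\x)\int\Theta(\omega,\x)\,d\Pr_{\y,\vv(\x)}(\omega)\,d\x .
\end{equation}
Let $V$ be a smooth section that depends measurably on the path and vanishes at all its sources. If $\Theta$ is uniformly Lipschitz along $V$, then
\begin{equation}\label{ibp}
\E\bigl[\partial_V\Theta-(V,\omega)\Theta\bigm|\x\bigr]=0.
\end{equation}
\end{lemma}

\begin{proof}
Reveal the values $\omega(y_i)$ one at a time. The next source is determined by the values already revealed, and almost surely differs from the earlier ones. So the next value has the usual Gaussian conditional density. Multiplying these densities and changing variables from $v_i$ to $x_i$ gives \eqref{dens}. Adding a multiple of $V$ to $\omega$ does not change the path. Thus \eqref{ibp} follows by differentiating \eqref{CM} with $Y=tV$.
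\end{proof}

\subsection{The plan of the proof}
Write $P=g_*$. We call $g$ \emph{regular} if
\[
\Bigl\|P^n-\sum_\theta e^{in\theta}\Pi_\theta\Bigr\|_{\B\to w}\le Ce^{-cn}
\]
for finitely many $\theta\in[0,2\pi)$ and operators $\Pi_\theta$ of finite rank. Let $\D$ be the set of mappings in $\PH^r$ that have finitely many ergodic Gibbs $u$-states, all of them hyperbolic SRB measures, with pairwise disjoint supports. We shall prove the following.

\begin{theorem}\label{open}
If $\D$ is dense in $\PH^r$, then Theorem \ref{main} holds for $r$.
\end{theorem}

\begin{theorem}\label{asreg}
For almost every $\omega\in\Omega_1$, the mapping $f_\omega$ is regular.
\end{theorem}

\begin{theorem}\label{dense}
$\D$ is dense in $\PH^r$.
\end{theorem}

These give Theorem \ref{main} for finite $r$. For $r=\infty$, take $\mathcal R^\infty=\PH^\infty\cap\bigcup_{r<\infty}\mathcal R^r$. It is dense because every $C^\infty$-open set contains all the smooth mappings of some $C^r$-open set.

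\section{Hyperbolic physical measures}\label{hyp}

We prove Theorem \ref{open}. In this section we work with the lifts and omit the hats. It suffices to find, in a given non-empty open set $\mathcal V\subset\PH^r$, a non-empty open subset $\mathcal W$ on which (a), (b) and (c) hold.

Choose $g_0\in\D\cap\mathcal V$ with the least possible number of ergodic Gibbs $u$-states. Call them $\mu_1,\dots,\mu_m$, and let $K_1,\dots,K_m$ be their supports. We call $i$ \emph{positive} or \emph{negative} according to the central exponent of $\mu_i$. Let $2\chi$ be the least absolute value of these exponents.

By (G1), the averaged iterates of any unstable disk in $K_i$ converge to $\mu_i$, so its iterates are dense in $K_i$. By \cite{Ka} there is a hyperbolic periodic orbit $O_i$ homoclinically related to $\mu_i$-typical points. Since $\mu_i$ is an SRB measure, $O_i\subset K_i$ and $W^s(O_i)$ accumulates on every point of $K_i$. For $g$ near $g_0$ put $L_i(g)=\overline{W^u(O_i(g))}$. This is a compact invariant $u$-saturated set.

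By the Pliss lemma, as in \cite{ABV}, there are $\delta,\theta>0$ with the following property. For $g$ near $g_0$, an ergodic measure with central exponent above $\chi$ gives mass more than $\theta$ to points whose unstable manifold contains a $(u+1)$-dimensional disk of radius $\delta$ about them.

By compactness and (G1), we can choose disjoint open neighborhoods $V_i$ of $K_i$, and then an open neighborhood $\mathcal W\subset\mathcal V$ of $g_0$, such that the following hold for $g\in\mathcal W$.
\begin{itemize}
\item[(i)] Every Gibbs $u$-state gives mass more than $1-\theta$ to $\bigcup V_i$. Its average central exponent is above $\chi$ if its support meets no negative $V_i$, and below $-\chi$ if its support meets no positive $V_i$.
\item[(ii)] A compact invariant $u$-saturated set that meets $V_i$ also meets $L_i(g)$. It contains $L_i(g)$ if $i$ is negative.
\item[(iii)] If $i$ is positive, $W^s(O_i(g))$ crosses transversally every $\delta$-disk as above that is centered in $V_i$.
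\end{itemize}
For (ii), note that every unstable disk through $V_i$ has an iterate passing close to $O_i(g)$. If $i$ is negative, this iterate crosses $W^s_{\rm loc}(O_i(g))$. If $i$ is positive, it contains a point on a strong stable leaf through $W^u_{\rm loc}(O_i(g))$.

By (i)--(iii), the support of each ergodic hyperbolic SRB measure of $g$ contains some $L_i(g)$. If $g\in\D\cap\mathcal W$, there are at least $m$ such supports and they are disjoint. So the sets $L_i(g)$ are disjoint, and (ii) gives
\begin{equation}\label{sep}
L_j(g)\cap V_i=\emptyset\qquad(i\ne j).
\end{equation}
The failure of \eqref{sep} is an open condition on $g$. As $\D$ is dense, \eqref{sep} holds for \emph{every} $g\in\mathcal W$.

Fix $g\in\mathcal W$. For negative $i$, the set $L_i(g)$ carries an ergodic Gibbs $u$-state $\mu_i(g)$. By \eqref{sep}, (i) and (ii), it has negative exponent and support $L_i(g)$. An ergodic Gibbs $u$-state whose support meets $V_i$ has typical unstable disks arbitrarily close to typical disks of $\mu_i(g)$. It therefore equals $\mu_i(g)$, by absolute continuity of Pesin stable manifolds. All other ergodic Gibbs $u$-states have exponent above $\chi$. This proves (a), and (b) follows from (G2).

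Let $\nu$ be an ergodic SRB measure with positive exponent. By (iii), its typical unstable manifolds accumulate on $W^u_{\rm loc}(O_i(g))$ for some positive $i$. By absolute continuity of the strong stable foliation, almost every point of $W^u_{\rm loc}(O_i(g))$ lies in the basin of $\nu$. So each positive $i$ corresponds to at most one such measure $\mu_i(g)$, and it is supported in $L_i(g)$. It exists by (b) and \eqref{sep}, because a neighborhood of $O_i(g)$ is attracted to $L_i(g)$. Thus $g$ has exactly $m$ physical measures.

Finally let $g_n\to g$ and $\mu_i(g_n)\to\nu$. Then $\nu$ is a Gibbs $u$-state of $g$, and $\nu(V_j)=0$ for $j\ne i$. If $i$ is negative, this gives $\nu=\mu_i(g)$. If $i$ is positive, the ergodic components of $\nu$ have positive central exponent. With one-dimensional center, entropy is upper semi-continuous jointly in the mapping and the measure \cite{CY,LVY}. Hence Pesin's entropy formula passes to $\nu$, and by Ruelle's inequality to its components. They are SRB measures by \cite{LY}, so again $\nu=\mu_i(g)$. This proves (c). \qed

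\section{Some estimates on close returns}\label{est}

\subsection{Isolated points}
Consider $q$ independent random orbits $(x^a_j)_{0\le j\le n}$, $1\le a\le q$, each under its own fixed sequence of mappings in $\U$. Each initial point is uniformly distributed on a part of an admissible manifold whose $n_0$-th image is an $r_0$-ball. Let $\delta>0$ be small, and assume that all mappings applied after time $n_0$ are $\delta$-close in $C^0$ to a single mapping in $\U$.

On each orbit, mark $k\ge4$ times in $[n_0,n]$ at mutual distance at least $\log_L(1/\delta)$. Add at most $n+1$ non-random points to the list of all the $x^a_j$. A marked point is \emph{isolated} if it is more than $\delta$ away from every other entry of the list. Let $I$ be the number of isolated marked points.

\begin{lemma}\label{isol}
The expectation of $\delta^I$ is at most $C_{k,q}\,n^{kq}\,\delta^{c_0q(\sqrt k-2)}$, where $c_0>0$ depends only on $\U$.
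\end{lemma}

\begin{proof}
Put $w=\lfloor\frac14\log_L(1/\delta)\rfloor$. For a single orbit, a \emph{return} at time $t\ge n_0$ is an event $d(x_t,\xi)\le\delta^{1/2}$, where $\xi$ is either a given point or $x_{t'}$ for a given $t'<t$. On a $t$-piece, the mapping $x_t\mapsto\xi$ contracts by the factor $\kappa$. By the choice of $r_0$, the event confines $x_t$ to a set of diameter $C\delta^{1/2}$. The $t''$-pieces meeting it, for $t''\ge t+w$, thus have relative volume at most $C(\delta^{1/2}+\kappa^w)\le C\delta^{2c_0}$, for a suitable $c_0\le1/4$. By the product rule, $h$ prescribed returns at $w$-separated times have probability at most $(C\delta^{2c_0})^h$.

Prescribe which marked points are isolated, and a $\delta$-close partner for each of the others. There are at most $C_{k,q}n^{kq}$ choices. On each orbit, at least $k/4$ marked points are of one and the same of the following types:
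\begin{enumerate}
\item isolated;
\item with a partner that is non-random, or earlier on the same orbit;
\item with a partner later on the same orbit;
\item with a partner on another orbit.
\end{enumerate}
Type (1) contributes the factor $\delta^{k/4}$, and type (2) gives $k/4$ separated returns.

For type (3), let $t_j$ be the marked times and $t_j'>t_j$ the times of the partners. If $\sqrt k/2$ of the $t'_j$ are $w$-separated, they give that many returns. Otherwise at least $\sqrt k/2$ of them lie in an interval of length less than $w$. Let $t^*$ be the largest of these. The corresponding points $x_{t_j+t^*-t'_j}$ are within $CL^w\delta$ of $x_{t^*}$, hence within $\delta^{1/2}$ of each other, and their times are $w$-separated. In both cases we get at least $\sqrt k/2-1$ separated returns.

For type (4), order the orbits either increasingly or decreasingly, so that at least half of all the marked points concerned have their partner on a preceding orbit. Once the preceding orbits are fixed, these are returns. Integrating the orbits in the reverse order, and using $k/8\ge\sqrt k/2-1$, we obtain the factor $\delta^{2c_0q(\sqrt k/2-1)}$.
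\end{proof}

\subsection{Interpolation of a bump function}
Fix a smooth even function $\chi\ge0$ on $\R^d$ of integral one, supported in the open unit ball. Let $0<2\eta<\rho\le1$, and let $\Sigma\subset\R^d$ be a finite set meeting the ball $B(0,\eta)$. Arrange the numbers $\min\{\rho,\max\{\eta,|y|\}\}$, $y\in\Sigma$, as $d_1\le d_2\le\cdots$, and put $d_j=\rho$ for $j>\#\Sigma$.

\begin{lemma}\label{interp}
There is $Y\in C_c^\infty(B(0,\rho))$, depending measurably on $\Sigma$, which equals $\chi(\cdot/\eta)$ on $\Sigma$ and satisfies
\[
\|Y\|_{C^s}\le\frac C{d_2d_3\cdots d_{s+1}},\qquad
\Bigl|Y(0)-\sum_{y\in\Sigma}\chi(y/\eta)\Bigr|\le C\,\#\Sigma\cdot\frac\eta{d_2}.
\]
\end{lemma}

\begin{proof}
If $R:=d_{s+1}\le2\eta$, take $Y=\chi(\cdot/\eta)$. Otherwise $B(0,R)$ contains $n\le s$ points of $\Sigma$. Call such a point $y$ inner if $|y|\le2\eta$ and outer if not. Let $n'\ge1$ be the number of inner points. The polynomial
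\[
p_1(x)=\prod_{y\text{ outer}}\bigl(1-x\cdot y/|y|^2\bigr)
\]
vanishes at the outer points and is at least $2^{-s}$ on $B(0,\eta)$.

Kergin interpolation \cite{Ke} matches a function at any $n'$ points of a ball by a polynomial of degree less than $n'$, whose coefficients are bounded by a constant times the $C^{n'-1}$ norm of the function, uniformly in the points. Apply it, after rescaling by $\eta$, to $\chi(\cdot/\eta)/p_1$ and the inner points. We get a polynomial $p_2$ with $|p_2(0)|\le C$, which is bounded by $C(R/\eta)^{n'-1}$ on $B(0,R)$. Hence $|p_1p_2|\le C\prod_{j=2}^n(R/d_j)$ on $B(0,R)$.

Let $Y$ be $p_1p_2$ times a standard cutoff that is supported in $B(0,R)$ and equals $1$ on $B(0,R/2)$. Each derivative costs a factor $C/R$, and $d_j=R$ for $n<j\le s+1$. This gives the first estimate. The second is trivial if $d_2\le2\eta$. Otherwise there is a single inner point $y$, and $Y(0)=\chi(y/\eta)/p_1(y)=\chi(y/\eta)+O(\eta/d_2)$.
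\end{proof}

\section{Almost sure regularity}\label{reg}

\subsection{Insertion of noise}
Take finitely many smooth vector fields $X_j$ spanning $TM$, and put $\tau_v(x)=\exp_x\sum v_jX_j(x)$. Let $S_\sigma$ be the average of $(\tau_{\sigma v})_*$ over $v$, with respect to a smooth probability density on the unit ball. Since $v\mapsto\tau_v(x)$ is a submersion near $0$, this operator has a smooth kernel, and
\begin{equation}\label{smooth}
\|S_\sigma\nu\|_{C^2}\le C\sigma^{-a_0}\|\nu\|_w
\end{equation}
for some constant $a_0$. Choose an integer $k$ with $c_0(\sqrt k-2)\ge4s(a_0+3)$, then a small $\epsilon>0$, and then a large integer $t_1$. Define
\[
l_i=\lceil\epsilon t_i\rceil,\qquad t_{i+1}=t_i+l_i,\qquad\sigma_i=L^{-2l_i},\qquad S_i=S_{\sigma_i}.
\]
For $P=(f_\omega)_*$ put
\[
T_1=P^{t_1},\qquad T_{i+1}=P^{l_i}(1-S_i)T_i,\qquad b_i(\omega)=\sigma_i^{-a_0-1}\|T_i\|_{\B\to w}.
\]
Both $T_i$, as an operator $\B\to w$, and $b_i$ are Lipschitz in $\omega\in\Omega_0$, with constant at most $e^{Ct_i}$.

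\begin{proposition}\label{tail}
For every $A>0$, we have $\Pr\{\omega\in\Omega_1: b_i(\omega)\ge1/2\}=O(e^{-At_i})$.
\end{proposition}

\begin{proof}
Let $i$ be large, and put $n=t_i$, $n_0=t_{i-k-1}$, $l=l_{i-k-1}$ and $\delta=L^{-l/s}$. As $\epsilon$ is small, $l_i\le2l$ and $n-n_0\le2(k+1)l$. Write $T_i=T'T''$, where
\[
T'=P^{l_{i-1}}(1-S_{i-1})\cdots P^{l_{i-k}}(1-S_{i-k})P^l .
\]
The operator $T''$ is an integral, with non-random weights of total variation at most $2^i$, of push-forwards by compositions of $n_0$ mappings of the form $\tau_v\circ f_\omega$. Fix the parameters $v$ of one such composition, and let $\nu_{z,\beta}$ be the corresponding measures \eqref{nuz}. We claim that, for even $q$ and real continuous $e$ with $|e|\le1$,
\begin{equation}\label{mom}
\E\bigl[F_0\langle T'\nu_{z,\beta},e\rangle^q\bigr]\le C_q\,n^{kq}\delta^{c_0q(\sqrt k-2)}\le C_q\,(n^k\sigma_i^{a_0+3})^q .
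\end{equation}

Expand the $q$-th power. We obtain $q$ orbits of length $n$ starting on $W_z$, together with the orbit of $z$ of length $n_0$. On each of the $q$ orbits, mark the sources of the $k$ steps that end at the times $t_{i-k},\dots,t_{i-1}$. Index the $kq$ marked steps by $\iota$. In the step $\iota$, the mapping $f_\omega$ is followed by $\tau_{\varepsilon_\iota v_\iota}$, where $|v_\iota|\le L^{-2l}$ and $\varepsilon_\iota\in\{0,1\}$.

By \eqref{dens}, the left side of \eqref{mom} is the integral, over the initial points and the $v_\iota$, of
\[
\int\Psi(\x)\sum_\varepsilon(-1)^{|\varepsilon|}w_\varepsilon(\x)\,d\x,\qquad
w_\varepsilon(\x)=j_\varepsilon(\x)\int F_0J_z^q\,d\Pr_{\y,\vv_\varepsilon(\x)} .
\]
Here $\Psi$ is the product of the factors $e$, $\beta$ and the indicator functions in \eqref{nuz}. It depends on the path only, and not on $\varepsilon$.

Now let $\varepsilon$ range over $[0,1]^{kq}$. Fix $\x$, and let $\mathcal I$ be the set of $\iota$ whose source is isolated. For $\iota\in\mathcal I$, varying $\varepsilon_\iota$ changes one entry of $\vv_\varepsilon(\x)$, at speed $O(L^{-2l})$. We realize this change by a section $Y$ supported in the $\delta$-ball about the source. Its speed in $C^s$ is $O(L^{-2l}\delta^{-s})=O(\delta)$. It vanishes near all other sources, and in particular does not affect $J_z$. So \eqref{CM} and \eqref{pair} give
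\[
\Bigl|\Bigl(\prod_{\iota\in\mathcal I}\partial_{\varepsilon_\iota}\Bigr)w_\varepsilon(\x)\Bigr|
\le C_q\,\delta^{\#\mathcal I}\,j_\varepsilon(\x)\int_{\Omega_0}J_z^q\,d\Pr_{\y,\vv_\varepsilon(\x)} .
\]
Up to sign, the alternating sum over $(\varepsilon_\iota)_{\iota\in\mathcal I}$ is the integral of this mixed derivative.

Apply \eqref{dens} in the reverse direction. The left side of \eqref{mom} is then bounded by $C_q$ times an average, over $\omega\in\Omega_0$, $\varepsilon$ and the $v_\iota$, of the integral of $J_z^q|\Psi|\delta^I$ over the initial points. The indicator functions confine each initial point to the preimage of the $r_0$-ball about $z_{n_0}$, whose volume is comparable to $J_z^{-1}$. Thus Lemma \ref{isol} proves \eqref{mom}.

We sum \eqref{mom} over the eigenfunctions by Minkowski's inequality, and apply Lemma \ref{net}. The maximum over $z\in Z_{n_0}$ costs a factor $e^{Cn/q}$ in $L^q$. Hence
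\[
\bigl(\E[F_0\|T_i\|^q_{\B\to w}]\bigr)^{1/q}\le C_q2^i\bigl(e^{Cn/q}n^k\sigma_i^{a_0+3}+L^{n-n_0}e^{-cn_0}\bigr)\le C_q\sigma_i^{a_0+2},
\]
provided that $\epsilon$ is small and $q$ is large. Here $2^i$ is bounded by a power of $n$. By Chebyshev's inequality, the probability in question is $O(\sigma_i^q)$ for every large even $q$.
\end{proof}

\subsection{The proof of Theorem \ref{asreg}}
Almost surely there is $i_0$ such that
\begin{equation}\label{good}
b_i(\omega)<1\quad\text{for all }i\ge i_0 .
\end{equation}
By \eqref{smooth}, $R_i=S_iT_i$ is a compact operator on $\B$, and \eqref{good} gives $\|R_i\|\le C\sigma_i$. For $t_i\le n<t_{i+1}$ put $E_n=P^{n-t_i}(1-S_i)T_i$, and put $E_n=P^n$ for $n<t_1$. Then
\[
P^n=\sum_{t_j\le n}P^{n-t_j}R_j+E_n,\qquad\|E_n\|_{\B\to w}\le C2^iL^{l_i}\sigma_i\le Ce^{-cn}.
\]
The series $R(z)=\sum z^{t_j}R_j$ and $E(z)=\sum z^nE_n$ converge on a disk of radius larger than one, and $R(0)=0$. By the analytic Fredholm theorem, $(1-R(z))^{-1}$ is meromorphic there, with principal parts of finite rank. So
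\begin{equation}\label{res}
\sum_{n\ge0}z^nP^n=E(z)(1-R(z))^{-1}
\end{equation}
extends meromorphically across the unit circle, as a family of operators from $\B$ to the completion in the weak norm. Since the $P^n$ are uniformly bounded, there are no poles inside the unit circle and those on it are simple. Cauchy's formula shows that $f_\omega$ is regular. \qed

Note for later use that $R(z)$ and $E(z)$ depend continuously on $\omega$ on the set where \eqref{good} holds with a fixed $i_0$.

\section{Physical measures with neutral central exponent}\label{neu}

\subsection{Consequences of regularity}
Let $g$ be regular. Put $\Pi=\Pi_0$ and $Q=(1+P)/2$, so that
\begin{equation}\label{Q}
\|Q^n-\Pi\|_{\B\to w}\le Ce^{-cn}.
\end{equation}
Being a uniform limit, $\Pi$ is weak$^*$ continuous on bounded subsets of $\B$. By (G1), every Gibbs $u$-state lies in the range of $\Pi$. So there are finitely many ergodic ones, $\mu_1,\dots,\mu_m$, with supports $K_1,\dots,K_m$.

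\begin{lemma}\label{struct}
We have $\Pi\nu=\mu_i$ for every unstable probability $\nu$ in $K_i$. The $K_i$ are disjoint, each $\mu_i$ has positive weight in $\Pi\m$, and $\int d(g^nx,\bigcup K_i)^\alpha d\m(x)$ decays exponentially for every $\alpha\in(0,1]$.
\end{lemma}

\begin{proof}
The first claim holds on typical leaves by the ergodic theorem, and on all leaves by continuity. If $x\in K_i\cap K_j$, take unstable manifolds through $x$ coming from $\hat K_i$ and $\hat K_j$. Their $n$-th images near $g^nx$ approach each other, so $\mu_i=\mu_j$ by continuity of $\Pi$.

For $\nu$ in $K_i$ and small $\sigma$, the measure $S_\sigma P\nu$ has bounded density, and its image under $\Pi$ is close to $\mu_i$. This gives the third claim.

The last integral is an almost periodic sequence plus an exponentially small one. The almost periodic part has mean zero and non-negative lower limit, so it vanishes.
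\end{proof}

By this lemma and (G2), \emph{a regular mapping belongs to $\D$ unless some $\mu_i$ has zero central exponent}.

Suppose that $\mu=\mu_1$ has zero central exponent, and put $K=K_1$. Let $\zeta$ be a Lipschitz function that equals $1$ near $K$ and $0$ near the other $K_i$, and put $\bar\varphi=\zeta\varphi$. This function has mean zero for every $\mu_i$. By \eqref{Q}, the series
\[
\Phi(\nu)=\frac12\sum_{n\ge0}\langle Q^n\nu,\bar\varphi\rangle
\]
defines a bounded functional on $\B$, and
\begin{equation}\label{poisson}
\Phi(\nu)-\Phi(P\nu)=\langle\nu,\bar\varphi\rangle .
\end{equation}
On a bounded subset of $\B$, the $n$-th term is at most $C\min\{e^{-cn},L^n\|\nu\|_w^c\}$. Hence $\Phi$ is H\"older continuous there, in the weak norm.

\subsection{Periodic orbits}

\begin{proposition}\label{per}
For almost every $\omega\in\Omega_1$, the support of each ergodic Gibbs $u$-state of $f_\omega$ with zero central exponent contains a periodic orbit with negative central exponent.
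\end{proposition}

\begin{proof}
Let $g$, $\mu$, $K$ be as above, and suppose that $K$ contains no such orbit. We show that $\varphi$ is a H\"older coboundary on $K$, and then that this has probability zero. Write $\varphi_n=\sum_{j<n}\varphi\circ g^j$.

\emph{Step 1: an integrable coboundary.}
No ergodic measure on $K$ has negative central exponent. Otherwise Katok's closing lemma would give periodic orbits with negative exponent arbitrarily close to $K$, with stable manifolds of a fixed size. These stable manifolds would cross unstable leaves of $\hat K$, and so the orbits would lie in $K$.

Let $T$ be large. Suppose that every local unstable leaf in $\hat K$ contains a point with $\varphi_n<-T$ for some $n$. By compactness $n$ may be taken bounded. Choose such a point, then another on the local leaf through its $n$-th image, and so on. The backward orbit of the last endpoint follows each of these segments, and changes its Birkhoff sum by at most a constant independent of $T$. This produces an invariant measure on $K$ with negative exponent, which is impossible.

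Hence $\varphi_n\ge-T$ for all $n$ on the support of some unstable probability $\nu$ in $K$. By \eqref{poisson}, $\int\varphi_n\,d\nu$ is bounded, so $\int|\varphi_n|\,d\nu\le C$. Then $\int|\varphi_n|\,dP^j\nu\le2C$ for all $j$, and $\Pi\nu=\mu$ gives $\int|\varphi_n|\,d\mu\le2C$. A function whose Birkhoff sums are bounded in $L^1$ is a coboundary in $L^1$ \cite{LS}. Thus $\varphi=h\circ g-h$ with $h\in L^1(\mu)$ and $\int h\,d\mu=0$.

\emph{Step 2: H\"older continuity.}
For $\hat x\in\hat K$, let $\nu_{\hat x}$ be the normalized volume on the unstable leaf, weighted by a fixed bump function of the distance to $\hat x$. It is H\"older in $\hat x$ for the weak norm, and $\int\nu_{\hat x}\,d\hat\mu\le C\mu$. By \eqref{poisson},
\[
\Phi(\nu_{\hat x})-\Phi(P^n\nu_{\hat x})=\int(h\circ g^n-h)\,d\nu_{\hat x}.
\]
Average over $n$, and use $\Phi(\mu)=0$ and the $L^1$ ergodic theorem. We get $\int h\,d\nu_{\hat x}=-\Phi(\nu_{\hat x})$ almost everywhere.

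The backward orbits $(x_{-j})$, $(y_{-j})$ of two typical points on a leaf visit a Lusin set for $h$, of measure more than $1/2$, simultaneously infinitely often. So $h(x)-h(y)=\sum_{j\ge1}(\varphi(x_{-j})-\varphi(y_{-j}))$. Consequently
\[
h(x)=-\Phi(\nu_{\hat x})+\int\sum_{j\ge1}\bigl(\varphi(x_{-j})-\varphi(y_{-j})\bigr)\,d\nu_{\hat x}(y)
\]
almost everywhere. The right side is a H\"older function on $\hat K$, and it solves the coboundary equation everywhere on $\hat K$. If the projections of two points are at distance $t$, their images after $c|\log t|$ steps are $t^{c'}$-close in $\hat K$. The equation then shows that $h$ descends to a H\"older function on $K$. We extend it to a H\"older function on $M$.

\emph{Step 3: a lower bound.}
Let $V$ be a small neighborhood of $K$ from a fixed countable family of open sets. Put $\xi=e^{\sqrt n}$, and partition $M$ into $O(\xi^{bd})$ cells of diameter at most $\xi^{-b}$, where $b$ now denotes a large integer. For $x_j=g^jx$, put $S(x)=\sum_{j=n}^{2n-1}\varphi^{[3n-j]}(x_j)$. Let $A_n$ be the set where $x_n,\dots,x_{2n}\in V$, and put
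\[
\Sigma_n=\sum_{\text{cells }D,D'}\Bigl|\int_{A_n\cap\{x_n\in D,\ x_{2n}\in D'\}}e^{i\xi S}\,d\m\Bigr|^2 .
\]
By Lemma \ref{struct}, most orbits stay very close to a single $K_i$ during $[n,2n]$, and $\m(A_n)\ge c$. The same lemma gives
\[
\int_{A_n}|S-h(x_{2n})+h(x_n)|\,d\m\le Ce^{-cn}.
\]
If $b$ is large, $\xi h$ is nearly constant on each cell. By the Schwarz inequality, $\Sigma_n\ge c\,\xi^{-2bd}$ for all large $n$.

\emph{Step 4: an upper bound.}
Fix $V$ and $b$, and define $\Sigma_n$ for every $g=f_\omega$. By the Borel--Cantelli lemma, it now suffices to show that $\E[F_0\Sigma_n]=O(\xi^{-A})$ for every $A$.

We have $\Sigma_n=\iint\Psi e^{i\xi(S(x)-S(x'))}d\m\,d\m$, where $\Psi$ is an indicator function of the two paths of length $3n$. Put $\delta=\xi^{-1/(2s)}$, and mark $k$ evenly spaced times in $[n,2n)$ on both orbits. By Lemma \ref{isol} with $n_0=0$ and $k$ large, the pairs with no isolated marked point have measure $O(\xi^{-A})$.

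If there is an isolated marked point $y$, choose a section $Y$, depending only on the paths, that is supported in the $\delta$-ball about $y$ and satisfies
\[
Y(y)=0,\qquad DY(y)=Df(y)\circ\pi^c,\qquad\|Y\|_{C^s}\le C\xi^{1/2}.
\]
Here $\pi^c$ is the orthogonal projection onto the orthogonal complement of $E^s_f$ in $E^{cs}_f$. This variation of $Df(y)$ preserves the invariant flag of $f$ and increases $\varphi_f(y)$ at unit speed. Since $\Omega_0$ is small, \eqref{varphi} shows that $|\partial_Y(S(x)-S(x'))|\ge1/2$. The derivatives of $S(x)-S(x')$ along $Y$ of each fixed order are bounded. So each integration by parts \eqref{ibp} along $Y$ gains a factor $C\xi^{-1/2}$. Repeating it proves the claim.
\end{proof}

\subsection{The proof of Theorem \ref{dense}: localization}
Suppose that some non-empty open subset of $\PH^r$ misses $\D$. Take $f$ smooth in it, and $\Omega_0$ so small that all $f_\omega$ belong to it. Then every regular $f_\omega$ has an ergodic Gibbs $u$-state with zero central exponent.

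Choose $i_0$ such that the set $\G$ of $\omega\in\Omega_1$ satisfying \eqref{good} has positive measure. Remove a null set, so that the conclusion of Proposition \ref{per} holds on $\G$ and every non-empty relatively open subset of $\G$ has positive measure. We shall several times replace $\G$ by such a subset.

\emph{Uniform convergence.} For $z$ near $1$ and $\omega$ near a point of $\G$, a finite-dimensional reduction expresses the invertibility of $1-R(z)$ as the non-vanishing of a determinant. This determinant is holomorphic in $z$ and continuous in $\omega$. Restrict to a neighborhood of a point at which its order of vanishing at $z=1$ is least. By Rouch\'e's theorem, it then has no zeros other than $1$ in a fixed disk about $1$. Now
\[
\sum_n w^nQ^n=(1-w/2)^{-1}\sum_n z^nP^n,\qquad z=\frac{w}{2-w}.
\]
For $|w|\le1+\varepsilon$, with $\varepsilon$ small, the point $z$ lies in that disk or in the open unit disk. By \eqref{res} and Cauchy's formula, \eqref{Q} holds uniformly on $\G$, and $\Pi=\Pi_\omega$ is continuous in $\omega$ and has bounded rank.

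\emph{The ergodic measures.} The rank is lower semi-continuous. Restrict to the set where it is largest. By (G1) and the continuity of $\Pi_\omega$, the simplex of Gibbs $u$-states varies continuously, and now it has a constant number of vertices. So we can label the vertices $\mu_i(\omega)$ continuously on a smaller set. The sets where $\mu_i(\omega)$ has zero exponent are finitely many, relatively closed, and cover $\G$. One of them has interior. We may therefore assume that $\mu_1(\omega)$ has zero exponent throughout $\G$.

\emph{The supports.} Let $\omega,\omega'$ be close to a point of $\G$. If $K_i(\omega)$ and $K_j(\omega')$ come very close, then, as in Lemma \ref{struct}, they carry unstable probabilities of bounded norm that are weakly close. Applying $\Pi_\omega$ and $\Pi_{\omega'}$ gives $i=j$. So, after one more restriction, a single function $\zeta$ serves for all $\omega\in\G$. Then
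\begin{equation}\label{decay}
|\langle Q^n\nu,\bar\varphi\rangle|\le Ce^{-cn}\|\nu\|_\B\qquad\text{uniformly on }\G .
\end{equation}

Fix $\omega^0\in\G$. Let $F_1\ge0$ be a smooth bump function on $\Omega$ that is positive at $\omega^0$ and supported in a sufficiently small ball about it. Let $\vartheta$ be the continuous piecewise linear function that equals $1$ on $[0,1/2]$, is affine on $[1/2,1]$, and vanishes on $[1,\infty)$. Put
\[
F=F_1\prod_{i\ge i_0}\vartheta(b_i).
\]
Then $\E F>0$, and $\{F>0\}\subset\G$ up to a null set.

The partial products are Lipschitz, and so G\^ateaux differentiable almost everywhere \cite[\S5.11]{Bo}. Almost surely they and their derivatives are eventually constant. We denote the limit of the derivatives by $DF$. It vanishes almost everywhere on $\{F=0\}$. All these derivatives are bounded by $C+C\sum_ie^{Ct_i}\mathbf 1[\omega\in\Omega_1,\ b_i\ge1/2]$, which is integrable by Proposition \ref{tail}. By dominated convergence, $F$ may be used as a factor in \eqref{ibp} after taking expectations, and $\E\|DF\|<\infty$.

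\subsection{A perturbation that delays orbits}
Let $p\in K_1(\omega^0)$ be a periodic point with negative central exponent. By Lemma \ref{struct}, every unstable disk in $K_1(\omega^0)$ has an iterate that crosses $W^s_{\rm loc}(p)$. So there is a non-periodic point $z_0\in K_1(\omega^0)$ whose orbit $(z_j)$ under $f_{\omega^0}$ converges to the orbit of $p$. Choose $\rho\ll r_0$ and a coordinate ball $B$ about $z_0$ at distance more than $2\rho$ from $\{z_j\}_{j\ge1}$. We may assume that $\zeta=1$ on the $\rho$-neighborhood of the orbit $(z_j)$.

Let $g=f_\omega$ with $\omega$ near $\omega^0$. Let $p_\omega$ be the continuation of $p$, let $\lambda<0$ be its central exponent, and let $\lambda^u$ be the sum of its positive exponents. We let $\ell\to\infty$ along integers with $z_\ell\to p$, and put
\[
J_j=e^{j\lambda^u},\qquad J=J_\ell,\qquad\eta\asymp\ell^{-10}J^{-1},\qquad N=\ell^2,
\]
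where $\eta$ is rounded to a power of $2$.

The \emph{depth} $\dep(y)$ of $y\in B$ is the largest $j\le\ell$ such that $d(g^iy,z_i)\le\rho$ for $1\le i\le j$. Since $p$ is hyperbolic, such a segment is exponentially close to the orbit of $p_\omega$ away from its ends. Hence, on any part of it of length $i$, the unstable Jacobian is comparable to $J_i$, and
\[
\|Dg^i\|\le CJ_i,\qquad\|Dg^i|_{E^{cs}}\|\le C,\qquad\varphi_i=i\lambda+O(1).
\]

For an orbit $(x_j)$, let $\Lambda(x_0)$ be the sum of $\prod_{j\in\mathcal J}J_{\dep(x_j)}$ over all sets $\mathcal J$ of at most $s+1$ times $j<2N$ with $x_j\in B$.

\begin{lemma}\label{pass}
$\int\Lambda\,d\m\le\ell^C$.
\end{lemma}

\begin{proof}
Prescribe the times $j_1<j_2<\cdots$ and the depths $l_1,l_2,\dots$. There are at most $\ell^C$ choices. The orbit avoids $B$ while it follows $(z_i)_{i\ge1}$, so $j_{i+1}>j_i+l_i$. In a $j_i$-piece, the points whose $j_i$-th iterate has depth at least $l_i$ lie in a single $r_0$-ball at time $j_i+l_i$. The $j_{i+1}$-pieces meeting them therefore have relative volume at most $C/J_{l_i}$. By the product rule, the event has measure at most $\prod(C/J_{l_i})$.
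\end{proof}

Fix a smooth submersion $\pr$ from a neighborhood of $p$ to $\R^u$, with $\pr(p)=0$ and kernel close to $E^{cs}$. Fix a ball $B^u\subset\R^u$ about $0$ and a smooth function $\beta:B\to[0,1]$ that equals $1$ near $z_0$. We take $B^u$ and $\supp\beta$ very small compared with $\rho$ and $B$. Let $\psi_1$ be a smooth probability density supported very near the center of $B^u$. The support of $F_1$ is chosen after these objects.

Let $\nu_1$ be the probability on $W^u_{\rm loc}(p_\omega)$ that projects to $\psi_1$. Let $k$ be a large multiple of the period, and let $\nu_2$ be the probability on $W^u_{\rm loc}(p_\omega)$ with $P^k\nu_2=\nu_1$. It projects to a density $\psi_2$. By \eqref{poisson}, for $\omega\in\G$,
\begin{equation}\label{gain}
\Phi(\nu_1)-\Phi(\nu_2)=-k\lambda+O(1),
\end{equation}
with an error independent of $k$. Using a fixed linear right inverse of the divergence, take a $C^1$ vector field $Z$ supported in $B^u$ with $\dv Z=\psi_1-\psi_2$. From now on, constants may depend on $k$ unless we say otherwise.

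Trivialize $f^*TM$ over $B$ by a frame whose first $u$ vectors span the axis of the cone field. For $y\in\supp\beta$ and small $v\in\R^d=\R^u\times\R^{d-u}$, put
\[
\pi(y,v)=\pr\bigl(g^{\ell-1}(\exp_{f(y)}v)\bigr),\quad A=\partial_v\pi|_{\R^u},\quad
\Xi(y,v)=\beta(y)\,|\det A|\,A^{-1}Z(\pi)\in\R^u,
\]
provided that the orbit of $\exp_{f(y)}v$ stays within $\rho$ of $z_1,\dots,z_\ell$. Put $\Xi=0$ otherwise. By hyperbolicity and the smallness of $B^u$ and $\supp\beta$, such an orbit with $\pi\in B^u$ in fact stays within $\rho/2$. So $\Xi$ is of class $C^1$. Observe that \emph{$\Xi$ and $\eta$ depend only on the restriction of $\omega$ to $M\setminus B$}.

Now evaluate at $v=\omega(y)$, and put
\[
\tilde X(y)=\Xi(y,\omega(y)),\qquad H_i(y)=\beta(y)\,|\det A|\,\psi_i(\pi),\qquad H=H_1-H_2,
\]
where $H_i$ is also extended by zero. Piola's identity gives
\begin{equation}\label{piola}
(\dv_v\Xi)(y,\omega(y))=H(y).
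\end{equation}

\begin{lemma}\label{size}
We have $|\tilde X|\le CJ\kappa^\ell$ and $|H_i|\le CJ$. For a tangent vector $w$ at $y$, put $|w|_\ell=\sum_{j\le\ell}|Dg^jw|$. Then
\[
|\partial_w\tilde X|\le CJ\kappa^\ell|w|_\ell,\qquad|\partial_wH_i|\le CJ|w|_\ell .
\]
\end{lemma}

\begin{proof}
We have $A=D(\pr\circ g^{\ell-1})\circ\mathbf e$, where $\mathbf e(y):\R^u\to T_{gy}M$ is $C^1$-bounded and has image in the cone. So $|\det A|\asymp J$ and $\|A^{-1}\|\le C\kappa^\ell$.

By the chain rule, $\partial_wA=\sum_{j=1}^\ell A'_j\Theta_jA_j$, where $A_j=Dg^{j-1}\mathbf e$, $A'_j=D(\pr\circ g^{\ell-j})$, and $\sum\|\Theta_j\|\le C|w|_\ell$. The operator $A_jA^{-1}A'_j$ is the projection onto the image of $A_j$ along the kernel of $A'_j$, and is uniformly bounded. Hence $|\partial_w\log|\det A||\le C|w|_\ell$. Also $\|A^{-1}A'_j\|\le C\kappa^j$ and $\|A_jA^{-1}\|\le C\kappa^{\ell-j}$, so $\|\partial_w(A^{-1})\|\le C\kappa^\ell|w|_\ell$. The lemma follows.
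\end{proof}

Put $p_n=2^{-N}\binom Nn$. For $x_j=g^jx_0$ define
\[
G=\sum_{n=0}^Np_n\,\zeta(x_n)\,\varphi^{[2N-n]}(x_n),\qquad
\mathcal M(\omega)=\int G\sum_{j<2N}H(x_j)\,d\m(x_0).
\]
The function $G$ is bounded, and it differs from $\sum p_n\bar\varphi(x_n)$ by $O(e^{-cN})$. By \eqref{decay},
\begin{equation}\label{mean}
\Bigl|\int G\,d\m\Bigr|\le Ce^{-cN}\qquad\text{on }\G .
\end{equation}

\begin{lemma}\label{lower}
If $k$ is large, then $\mathcal M(\omega)\ge1$ for all large $\ell$ and all $\omega\in\G\cap\supp F_1$.
\end{lemma}

\begin{proof}
Let $\nu=\psi\m_W$ be admissible. The functions $H_i$ are supported on a bounded number of disks in $W$ that meet $\supp\psi$. These have diameter $O(\kappa^\ell)$, and $\pr\circ g^\ell$ maps each of them diffeomorphically onto $B^u$. On such a disk, the image of $H_i\nu$ has density $\psi_i\Gamma$, where
\[
\Gamma=\psi\,\beta\,|\det A|\big/\bigl|\det D(\pr\circ g^\ell)|_{TW}\bigr| .
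\]
The ratio of determinants is a smooth positive function of $\mathbf e$, $Dg|_{TW}$ and $\ker D(\pr\circ g^{\ell-1})$. This kernel is exponentially close to the H\"older bundle $E^{cs}$. So $\Gamma$ is bounded, independently of $k$, and its oscillation is $O(e^{-c\ell})$. In particular,
\begin{equation}\label{Hnu}
|\langle\nu,H_i\rangle|\le C\|\nu\|_\B,\qquad|\langle\nu,H\rangle|\le Ce^{-c\ell}\|\nu\|_\B,
\end{equation}
with $C$ independent of $k$.

The image of each disk under $g^\ell$ is exponentially close to $W^u_{\rm loc}(p_\omega)$. Moreover $\|P^\ell(H_i\nu)\|_\B\le C$ by Lemma \ref{size}. For $\mu^*=\Pi\m$ and $\gamma=\langle\mu^*,H_1\rangle$, we therefore have
\[
P^\ell(H\mu^*)=\gamma(\nu_1-\nu_2)+o(1)\quad\text{in the weak norm.}
\]
By Lemma \ref{struct} and continuity in $\omega$, the Gibbs $u$-state $\mu^*$ gives a definite mass to a small neighborhood of $z_0$. Its local leaves through this neighborhood contain disks as above on which $\beta=1$. So $\gamma\ge c>0$, with $c$ independent of $k$ and $\ell$. Now \eqref{poisson}, \eqref{Hnu}, \eqref{gain} and the continuity of $\Phi$ give
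\begin{align*}
\Phi(P(H\mu^*))&=\Bigl\langle H\mu^*,\sum_{j=1}^{\ell-1}\varphi\circ g^j\Bigr\rangle+\Phi(P^\ell(H\mu^*))\\
&=\ell\lambda\langle\mu^*,H\rangle+\gamma k|\lambda|+O(1)+o(1).
\end{align*}
The term $O(1)$ is independent of $k$. So this is at least $2$ if $k$, and then $\ell$, are large.

It remains to show that $\mathcal M=\Phi(P(H\mu^*))+o(1)$. We may replace $G$ by $\sum p_n\bar\varphi(x_n)$. The terms with $j\ge n$ are $p_n\langle P^{j-n}(\bar\varphi P^n\m),H\rangle$. Approximate $\bar\varphi$ within $\ell^{-10}$ by a function of Lipschitz norm at most $\ell^C$. Then \eqref{Hnu} shows that these terms add up to $o(1)$.

By the binomial expansion of $Q^N$, the terms with $j<n$ add up to
\[
\frac12\sum_{i<N}\bigl\langle Q^iP(H\,Q^{N-1-i}\m),\bar\varphi\bigr\rangle .
\]
We have $\|H\|_{\rm Lip}\le e^{C\ell}$. So the terms with $i\ge\ell^{3/2}$ are negligible by \eqref{decay}, both here and in the series for $\Phi(P(H\mu^*))$. In the others, \eqref{Q} lets us replace $Q^{N-1-i}\m$ by $\mu^*$, with an error $O(\exp(C\ell^{3/2}-c\ell^2))$.
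\end{proof}

\subsection{The proof of Theorem \ref{dense}: conclusion}
Since $\E F>0$, the following lemma contradicts Lemma \ref{lower}.

\begin{lemma}
$\E[F\mathcal M]\to0$ as $\ell\to\infty$.
\end{lemma}

\begin{proof}
Put $\chi_\eta=\eta^{-d}\chi(\cdot/\eta)$ in the coordinates of $B$. Fix $x_0$, and let $\Sigma=B\cap\{x_j\}_{j<2N}$. For $z\in\supp\beta$, apply Lemma \ref{interp} with origin $z$ and a fixed small radius, and multiply by $\eta^{-d}$. We obtain a function $Y_z$, supported in $B$, that agrees with $\chi_\eta(\cdot-z)$ on $\Sigma$. If $\Sigma$ misses $B(z,\eta)$, we take $Y_z=0$. Put
\[
X=\int\tilde X(z)\,\chi_\eta(\cdot-z)\,dz,\qquad Y=\int\tilde X(z)\,Y_z\,dz .
\]

\emph{An identity.} For $1\le i\le u$, let $V$ be $\chi_\eta(\cdot-z)-Y_z$ times the $i$-th vector of the frame. It vanishes at the sources of the path. Apply \eqref{ibp} to $V$ and $\Theta=FG\tilde X^i(z)$. We do this separately for each of the finitely many values of $\eta$, which is unchanged by translation along $V$. The field $\Xi$ is unchanged too, so $\tilde X(z)$ varies only through $\omega(z)$.

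Sum over $i$, use \eqref{piola}, and integrate over $z$ and $x_0$. The result is
\begin{equation}\label{id}
\begin{aligned}
\E\int FG\Bigl(\int H(z)Y_z(z)\,dz\Bigr)d\m
={}&\E\Bigl[\Bigl(F\chi_\eta(0)\int H\,dz+DF(X)-(X,\omega)F\Bigr)\int G\,d\m\Bigr]\\
&-\E\int G\,\bigl(DF(Y)-(Y,\omega)F\bigr)\,d\m\\
&+\E\int F\,\partial_{X-Y}G\,d\m .
\end{aligned}
\end{equation}
We show that the three terms on the right tend to zero, and that the left side is $\E[F\mathcal M]+o(1)$.

\emph{The first term.} The factor in front of $\int G\,d\m$ does not depend on $x_0$, and is at most $e^{C\ell}(F+\|DF\|)$. By \eqref{mean} the term is $O(e^{C\ell-c\ell^2})$.

\emph{The second term.} Let $z$ be in the support of $\tilde X$ or $H$. Its orbit follows $(z_i)$ within $\rho/2$ for $\ell$ steps. If $y\in B$ has depth $l<\ell$, the segment from $z$ to $y$ reaches length $\rho/2$ within $l+1$ steps. Hence $|y-z|\ge c/J_l$. It follows that points within $2\eta$ of $z$ have depth $\ell$, and that
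\begin{equation}\label{cost}
\max\{\eta,|y-z|\}^{-1}\le C\ell^{10}J_{\dep(y)}\qquad(y\in B).
\end{equation}
The $z$ with $Y_z\neq0$ lie in the $\eta$-balls about the points of $\Sigma$. So Lemmas \ref{interp} and \ref{size} give
\[
\|Y\|_{C^s}\le\ell^C\kappa^\ell\Lambda(x_0).
\]
Here the factor $J$ in the bound for $|\tilde X|$ is assigned to the point of $\Sigma$ nearest to $z$, which has depth $\ell$. The factors $1/d_2,\dots,1/d_{s+1}$ are assigned to other points by \eqref{cost}. By Lemma \ref{pass} and \eqref{pair}, the second term is at most $\ell^C\kappa^\ell\,\E[F+\|DF\|]$.

\emph{The third term.} The section $X-Y$ vanishes on the orbit, so \eqref{varphi} applies and gives
\[
|\partial_{X-Y}G|\le C\sum_{j<2N}\bigl(\|DX(x_j)|_{E^{cs}}\|+e^{-cN}\|X\|_{C^1}+\|Y\|_{C^1}\bigr).
\]
The last two summands are negligible by the above.

Let $y\in\supp X$, so that $y$ has depth $\ell$, and let $w\in E^{cs}(y)$ be a unit vector. Then $|Dg^i(y)w|\le C$ for $i\le\ell$. If $|y'-y|\le\eta$, telescoping gives
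\[
|Dg^j(y')w-Dg^j(y)w|\le C\sum_{i<j}J_{j-i}\cdot J_i\eta\le C\ell J\eta\le1\qquad(j\le\ell).
\]
So $|w|_\ell\le C\ell$ at every such $y'$. By Lemma \ref{size}, $\|DX(y)|_{E^{cs}}\|\le C\ell J\kappa^\ell$. Hence the first summands add up to at most $C\ell\kappa^\ell\Lambda$, and the third term tends to zero.

\emph{The left side.} By the second estimate of Lemma \ref{interp} and \eqref{cost},
\[
\Bigl|\int H(z)Y_z(z)\,dz-\sum_{j<2N}(\chi_\eta*H)(x_j)\Bigr|\le\ell^CJ^{-1}\Lambda(x_0).
\]
The integral of this tends to zero by Lemma \ref{pass}. Finally, Lemma \ref{size} gives $|\chi_\eta*H-H|\le C\eta J^2\le C\ell^{-10}J$. This difference is supported on points of depth $\ell$, and $x_j$ is such a point with probability at most $C/J$. So replacing $\chi_\eta*H$ by $H$ costs $O(N\ell^{-10})$. The left side of \eqref{id} is thus $\E[F\mathcal M]+o(1)$.
\end{proof}

This contradiction proves Theorem \ref{dense}, and completes the proof of Theorem \ref{main}.

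\begin{thebibliography}{HYY}
\bibitem[ABV]{ABV} J. F. Alves, C. Bonatti, M. Viana, \emph{SRB measures for partially hyperbolic systems whose central direction is mostly expanding}, Invent. Math. 140 (2000).
\bibitem[AV]{AV} M. Andersson, C. H. V\'asquez, \emph{Statistical stability of mostly expanding diffeomorphisms}, arXiv:1710.07970.
\bibitem[BB]{BB} A. Baraviera, C. Bonatti, \emph{Removing zero Lyapunov exponents}, Ergodic Theory Dynam. Systems 23 (2003).
\bibitem[Bog]{Bo} V. I. Bogachev, \emph{Gaussian measures}, Amer. Math. Soc., 1998.
\bibitem[BDV]{BDV} C. Bonatti, L. J. D\'iaz, M. Viana, \emph{Dynamics beyond uniform hyperbolicity}, Springer, 2005.
\bibitem[BV]{BV} C. Bonatti, M. Viana, \emph{SRB measures for partially hyperbolic systems whose central direction is mostly contracting}, Israel J. Math. 115 (2000).
\bibitem[Bor]{Bor} R. T. Bortolotti, \emph{Physical measures for certain partially hyperbolic attractors on 3-manifolds}, Ergodic Theory Dynam. Systems 39 (2019).
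\bibitem[CM]{CM} Y. Cao, Z. Mi, \emph{Physical measures for partially hyperbolic systems with $u$-definite subbundles}, arXiv:2610.24743.
\bibitem[CY]{CY} W. Cowieson, L.-S. Young, \emph{SRB measures as zero-noise limits}, Ergodic Theory Dynam. Systems 25 (2005).
\bibitem[D]{D} D. Dolgopyat, \emph{On differentiability of SRB states for partially hyperbolic systems}, Invent. Math. 155 (2004).
\bibitem[GL]{GL} S. Gou\"ezel, C. Liverani, \emph{Banach spaces adapted to Anosov systems}, Ergodic Theory Dynam. Systems 26 (2006).
\bibitem[HYY]{HYY} Y. Hua, F. Yang, J. Yang, \emph{A new criterion of physical measures for partially hyperbolic diffeomorphisms}, Trans. Amer. Math. Soc. 373 (2020).
\bibitem[Ka]{Ka} A. Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES 51 (1980).
\bibitem[Ke]{Ke} P. Kergin, \emph{A natural interpolation of $C^K$ functions}, J. Approx. Theory 29 (1980).
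\bibitem[LY]{LY} F. Ledrappier, L.-S. Young, \emph{The metric entropy of diffeomorphisms I}, Ann. of Math. 122 (1985).
\bibitem[LVY]{LVY} G. Liao, M. Viana, J. Yang, \emph{The entropy conjecture for diffeomorphisms away from tangencies}, J. Eur. Math. Soc. 15 (2013).
\bibitem[LS]{LS} M. Lin, R. Sine, \emph{Ergodic theory and the functional equation $(I-T)x=y$}, J. Operator Theory 10 (1983).
\bibitem[Pa]{Pa} J. Palis, \emph{A global view of dynamics and a conjecture on the denseness of finitude of attractors}, Ast\'erisque 261 (2000).
\bibitem[PS]{PS} Y. Peres, W. Schlag, \emph{Smoothness of projections, Bernoulli convolutions, and the dimension of exceptions}, Duke Math. J. 102 (2000).
\bibitem[SVV]{SVV} R. Saghin, P. Valenzuela-Henr\'iquez, C. H. V\'asquez, \emph{Regularity with respect to the parameter of Lyapunov exponents for diffeomorphisms with dominated splitting}, arXiv:2002.08459.
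\bibitem[Sa]{Sa} O. Sarig, \emph{Subexponential decay of correlations}, Invent. Math. 150 (2002).
\bibitem[SW]{SW} M. Shub, A. Wilkinson, \emph{Pathological foliations and removable zero exponents}, Invent. Math. 139 (2000).
\bibitem[T]{T} M. Tsujii, \emph{Physical measures for partially hyperbolic surface endomorphisms}, Acta Math. 194 (2005).
\bibitem[VY]{VY} M. Viana, J. Yang, \emph{Physical measures and absolute continuity for one-dimensional center direction}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 30 (2013).
\bibitem[WG]{WG} C. Wormell, G. Gottwald, \emph{On the validity of linear response theory in high-dimensional deterministic dynamical systems}, J. Stat. Phys. 172 (2018).
\end{thebibliography}

\end{document}
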